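# Equivalence of polyregular functions is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is decidable whether two polyregular functions are equal. Equivalently, the equivalence problem is decidable for deterministic pebble transducers on words. The result follows from an explicit bound on the size of a smallest input on which two MSO interpretations differ, and it also holds for tree inputs. We then show that finite-valued polyregular relations decompose effectively into functions and have decidable equivalence.

## 1. Introduction

Equivalence is undecidable for nondeterministic one-way transducers [16]. A central question of transducer theory, pursued by Filiot, Jecker, Löding and Winter [12], is which transductions do have decidable equivalence.

The outstanding open case is the class of *polyregular functions* [2]. These are the word-to-word functions computed by pebble transducers, by for-programs, or by MSO interpretations of arbitrary dimension [5]. Bojańczyk asked in 2018 whether their equivalence is decidable [2]; see also [3]. The question is stated as open in [4] and, in November 2026, in [25].

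### Previous results

Equivalence was known to be decidable for the following models.

- **Linear growth:** deterministic two-way transducers (Gurari [17]) and deterministic MSO tree transducers (Engelfriet and Maneth [11]).
- **Copyful models:** copyful streaming string transducers (Filiot and Reynier [14]) and deterministic top-down tree-to-string transducers (Seidl, Maneth and Kemper [21]). These cover marble transducers [10], but not all polyregular functions [20].
- **Unary output:** polyregular functions with a one-letter output alphabet (Douéneau-Tabot [9]).
- **Finite-valued models:** one-way and two-way transducers (Culik and Karhumäki [8]; see also [24, 12]), and copyless streaming string transducers (Muscholl and Puppis [19]). The latter decompose into finite unions of functions [13]. All have linear growth.

On the negative side, equivalence is undecidable for the higher-order extension of polyregular functions [4].

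### New results

**Theorem 1.** *Equivalence of polyregular functions is decidable. So are equivalence of tree-to-word MSO interpretations of any dimension, and equivalence of two polyregular functions on a given context-free language.*

Theorem 1 follows from a small-witness theorem. The number $C$ below is defined in Section 2 and is computable from the input alphabet, $k$ and $r$.

**Theorem 2.** *Let $f_1,g_1,\dots,f_\ell,g_\ell$ be MSO interpretations of dimension $k$ and quantifier rank at most $r$, from words to words or from trees to words. If some input $w$ satisfies $f_j(w)\neq g_j(w)$ for all $j$, then some such input has size at most $\ell^2(2C)^{1300k}$.*

No attempt is made to optimise the constants.

A *polyregular relation* is a relation of the form $\{(\mathrm{in}(v),f(v)) : v\in S\}$, where $S$ is a regular language of "runs", $\mathrm{in}$ is a letter-to-letter morphism, and $f$ is polyregular. It is *$\ell$-valued* if each input has at most $\ell$ outputs, and *finite-valued* if it is $\ell$-valued for some $\ell$. Apart from the empty input, this covers all the finite-valued models listed above.

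**Theorem 3.**

1. *Given a polyregular relation and $\ell\ge1$, one can decide whether the relation is $\ell$-valued.*
2. *Every $\ell$-valued polyregular relation is effectively a union of $\ell$ polyregular functions, each restricted to a regular domain.*
3. *Inclusion of a polyregular relation in a finite-valued one is decidable. In particular, equivalence of finite-valued polyregular relations is decidable.*

### Method

Suppose that $w$ is a smallest input with $f(w)\ne g(w)$, and that $w$ is large. It contains many disjoint pieces that can be replaced by smaller pieces of the same MSO type. Replacing the pieces indexed by a set $D$ gives an input $w_D$. By minimality, $f(w_D)=g(w_D)$ whenever $D\neq\emptyset$. Hence, for any function $\Phi$ from words to numbers,
$$D\mapsto \Phi(f(w_D))-\Phi(g(w_D))$$
vanishes everywhere on a Boolean cube except possibly at one corner.

Section 3 finds a function $\Phi$ that depends smoothly on distances between positions and is not too small at that corner. Sections 4 and 5 show that this is impossible when the cube has large dimension.

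The plan of Section 3 comes from the work of Burudgunte, Valiant and Wang on trace reconstruction [7]. They zoom out around the first mismatch and pass between scales by a linearity test on Fourier phases. Their theorem concerns independent random deletions. We need different statistics, and prove the required statement from scratch. The use of harmonic measure follows Borwein and Erdélyi [6].

## 2. Preliminaries

An *input* is a finite word or a finite binary tree over a finite alphabet. A word is a structure with its order and letter predicates. A tree has letter predicates and left-child and right-child relations, and either child of a node may be absent. The *size* of an input is its number of elements.

An *MSO interpretation of dimension $k\ge1$* consists of a formula $\varphi_a(\bar x)$ for each output letter $a$ and a formula $\varphi_<(\bar x,\bar y)$, where $\bar x,\bar y$ are $k$-tuples of element variables. On each input, the sets defined by the $\varphi_a$ must be disjoint, and $\varphi_<$ must define a strict linear order on their union. This labelled order is the output word.

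By [5], the polyregular functions are exactly those that agree with an MSO interpretation on words of length at least two. The translation from the other models into interpretations is effective. Polyregular functions contain the rational functions, are closed under composition, and have regular preimages of regular languages [2].

Write $\equiv_q$ for agreement on all MSO formulas of quantifier rank at most $q$. We use its standard characterisation by Ehrenfeucht–Fraïssé games, and the fact that on words it is a congruence with finitely many classes, all regular [18, Ch. 7].

For word inputs, a *piece* is a nonempty word. For tree inputs, a *piece* is a nonempty tree in which at most one absent child is designated as a *hole*. Unary predicates mark the root, the parent of the hole, and the side of the hole.

Let $C$ be an integer such that **every piece is $\equiv_{r+k}$-equivalent to a piece of size less than $C$**. Such a $C$ is computable: list the finitely many types of rank $r+k$, decide which are realised by pieces, and find a piece of each such type. This uses the decidability of MSO on finite words and trees.

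We also use the Poisson inequality [15, Ch. II]. If $F$ is entire and $|F|\le1$ on $\operatorname{Re}s\ge0$, then for $\sigma>0$,
$$\log|F(\sigma+iy)|\le\int_{\mathbb R}\frac{\sigma}{\pi(\sigma^2+(y-\xi)^2)}\,\log|F(i\xi)|\,d\xi. \tag{1}$$

## 3. Separating two words by a smooth statistic

For $B\ge1$, define the sector
$$\mathcal C_B=\{\lambda\in\mathbb C: |\lambda|\le B\operatorname{Re}\lambda\}.$$
A *test* $\tau$ of *order* $t\ge 1$ and *aperture* $B$ consists of:

- a Boolean combination $\pi(q_1,\dots,q_t)$ of conditions "$q_\mu<q_\nu$" and "position $q_\mu$ carries the letter $a$", which implies $q_\mu\le q_1$ for all $\mu$;
- numbers $\lambda_{\mu\nu}\in\mathcal C_B$ for $1\le\mu,\nu\le t$.

We call $q_1$ the *anchor*. For a word $W$ and $\bar q\in\{1,\dots,|W|\}^t$, put
$$\tau_W(\bar q)=\exp\Big(-\sum_{\mu,\nu}\lambda_{\mu\nu}|q_\mu-q_\nu|\Big)$$
if $\pi(\bar q)$ holds in $W$, and $\tau_W(\bar q)=0$ otherwise. A *statistic* of order $t$ and aperture $B$ is a function
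$$\Phi(W)=\sum_{\bar q}\tau_W(\bar q)\,e^{-sq_1},$$
where $\tau$ is such a test and $s\in\mathcal C_B$.

**Proposition 4.** *Let $J\ge1$ be an integer, and let $U\ne V$ be words of length at most $2^{J^2}$. There is a statistic $\Phi$ of order at most $4^J$ and aperture $11\cdot2^J$ such that*
$$|\Phi(U)-\Phi(V)|\ge\exp(-10^{7J}).$$

The point is that the order, the aperture and $10^{7J}$ are all subpolynomial in the length bound $2^{J^2}$.

For the rest of this section, put $Q=2^J$, $L=Q^J$ and $B=11Q$. All tests have aperture $B$. Let $p\le L$ be the first position at which $U$ and $V$ differ, possibly because one of them has ended.

For a test $\tau$ of order $t$ and $n\in\mathbb Z$, define
$$\alpha_\tau(n)=(2L)^{-t}\sum_{\bar q:\ q_1=p+n}\tau_U(\bar q),\qquad \beta_\tau(n)=(2L)^{-t}\sum_{\bar q:\ q_1=p+n}\tau_V(\bar q).$$
Both sequences have finite support and $\ell^1$-norm at most $1/2$. Since the anchor is the rightmost position inspected, $\gamma_\tau=\alpha_\tau-\beta_\tau$ **vanishes for $n<0$**. Let
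$$G_\tau(s)=\sum_{n\ge0}\gamma_\tau(n)e^{-sn}.$$
For $x>0$, let $H(x,t,K)$ be the following assertion:

> $|G_\tau(s)|\le e^{-K}$ for every test $\tau$ of order at most $t$ and every $s$ with $\operatorname{Re}s=x$ and $|\operatorname{Im}s|\le21x$.

**Lemma 5.** *If $K\ge J$, then $H(x,4t,10^6K)$ implies $H(Qx,t,K)$.*

*Proof.* Fix a test $\tau$ of order at most $t$, and drop the subscript $\tau$. Set
$$X=Qx,\qquad \kappa=20000K,\qquad h=x/\sqrt\kappa,\qquad \delta=e^{-\kappa/2},\qquad \omega(n)=e^{-h^2n^2/2}.$$
Define the windowed transforms
$$a(\xi)=\sum_n\alpha(n)\omega(n)e^{-i\xi n},\qquad b(\xi)=\sum_n\beta(n)\omega(n)e^{-i\xi n},$$
$$\widetilde G(s)=\sum_{n\ge0}\gamma(n)\omega(n)e^{-sn}.$$
For real $\xi$ we have $|a(\xi)|,|b(\xi)|\le1$ and $\widetilde G(i\xi)=a(\xi)-b(\xi)$. Also $|\widetilde G|\le1$ on $\operatorname{Re}s\ge0$.

Below, $Z,Z_1,Z_2,\dots$ are independent standard Gaussian variables. Recall that $\Pr[|Z|>v]\le2e^{-v^2/2}$ for $v\ge0$.

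**Step 1: products with small total frequency nearly agree.**

Write $z^{[1]}=z$ and $z^{[-1]}=\bar z$. Call a list $(\xi_j,\epsilon_j)_{j=1}^d$ *balanced* if $1\le d\le4$, $\xi_j\in[0,2X]$, $\epsilon_j=\pm1$, and $|\sum_j\epsilon_j\xi_j|\le x$. We claim that every balanced list satisfies
$$\Big|\prod_j a(\xi_j)^{[\epsilon_j]}-\prod_j b(\xi_j)^{[\epsilon_j]}\Big|\le36\delta^6. \tag{2}$$

The difference in (2) equals
$$\sum_{\bar n\in\mathbb Z^d}\Delta(\bar n)\prod_j\omega(n_j)e^{-i\epsilon_j\xi_jn_j},
\qquad\text{where}\quad \Delta(\bar n)=\prod_j\alpha(n_j)^{[\epsilon_j]}-\prod_j\beta(n_j)^{[\epsilon_j]}.$$
We have $\sum|\Delta(\bar n)|\le1$, and $\Delta(\bar n)=0$ if all $n_j$ are negative.

Partition $\mathbb Z^d$ into regions $R_1,\dots,R_d$, where $\bar n\in R_o$ if $o$ is the first index at which $n_j$ is maximal. Fix $o$. Put $c_o=dx$, and $c_j=-x$ for $j\ne o$.

The identity $\mathbb E e^{ivZ}=e^{-v^2/2}$ gives, for every real $c$,
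$$\omega(n)=e^{c^2/(2h^2)}\,\mathbb E\big[e^{icZ/h}e^{-(c+ihZ)n}\big].$$
Apply this to $\omega(n_j)$ with $c_j$ and $Z_j$, and put
$$s_j=c_j+i(\epsilon_j\xi_j+hZ_j),\qquad s=\sum_js_j.$$
Since $\sum_jc_j^2\le19x^2$, the contribution of $R_o$ has modulus at most $e^{19\kappa/2}\,\mathbb E|Y|$, where
$$Y=\sum_{\bar n\in R_o}\Delta(\bar n)e^{-\sum_js_jn_j}
=\sum_{\bar n\in R_o}\Delta(\bar n)\,e^{-sn_o}\prod_{j\ne o}e^{s_j(n_o-n_j)}.$$
Here $\operatorname{Re}s=x$, and $\operatorname{Re}s_j=-x$ for $j\ne o$. Every nonzero term has $n_o\ge0$ and $n_o\ge n_j$. Hence $|Y|\le1$ for all values of the $Z_j$.

Now suppose that $|hZ_j|\le5x$ for all $j$. This fails with probability at most $8e^{-25\kappa/2}$. Then $|\operatorname{Im}s|\le21x$. For $j\ne o$ we also have $|s_j|\le(2Q+6)x$, so $-s_j\in\mathcal C_B$.

Build a test $\tau'$ as follows.

- Take $d$ copies of $\tau$ on disjoint variables, conjugating the coefficients of copy $j$ if $\epsilon_j=-1$.
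- Require their anchors to be ordered as in $R_o$, and use the anchor of copy $o$ as the new anchor.
- For $j\ne o$, give the distance between the anchors of copies $j$ and $o$ the coefficient $-s_j$. All other new coefficients are zero.

This test has order at most $4t$, and $Y=G_{\tau'}(s)$. By hypothesis, $|Y|\le e^{-10^6K}=e^{-50\kappa}$.

Summing over $o$, the left side of (2) is at most
$$4e^{19\kappa/2}\big(e^{-50\kappa}+8e^{-25\kappa/2}\big)\le36e^{-3\kappa}=36\delta^6.$$

**Step 2: $\widetilde G$ is small on a large set of frequencies.**

Call $\xi\in[0,2X]$ *loud* if $|a(\xi)-b(\xi)|>\delta$, and *quiet* otherwise. We claim that the quiet frequencies have measure at least $X/2$. Suppose not.

At a loud $\xi$, one of $|a(\xi)|,|b(\xi)|$ exceeds $\delta/2$. By (2) for the list $(\xi,1),(\xi,-1)$, their squares differ by at most $36\delta^6\le\delta^2/8$. So both exceed $\delta/3$.

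For loud $\xi$, put $u(\xi)=b(\xi)/a(\xi)$ and $\phi(\xi)=\arg u(\xi)\in\mathbb R/2\pi\mathbb Z$. Let $\|\cdot\|$ denote distance to $0$ in this group, and put $\eta=2916\,\delta^2<1$. Dividing (2) by the product of the $a$'s shows that every balanced list of loud frequencies satisfies
$$\Big|\prod_ju(\xi_j)^{[\epsilon_j]}-1\Big|\le\eta,
\qquad\text{and hence}\qquad
\Big\|\sum_j\epsilon_j\phi(\xi_j)\Big\|\le2\eta. \tag{3}$$

Choose a loud $\zeta\in[0,X]$. For each $j=0,\dots,Q$, choose $y_j\in[0,X]$ such that both $y_j$ and $y_j+j\zeta/Q$ are loud. This is possible because each requirement excludes a set of measure less than $X/2$. Put
$$\theta_j=\phi(y_j+j\zeta/Q)-\phi(y_j),$$
so that $\theta_0=0$.

Since $\zeta/Q\le x$, applying (3) to four frequencies gives $\|\theta_{j+1}-\theta_j\|\le2\eta$. Applying it to three frequencies gives $\|\theta_Q-\phi(\zeta)\|\le2\eta$. Therefore $\|\phi(\zeta)\|\le2(Q+1)\eta$.

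Applying (3) to $(\zeta,1),(\zeta,-1)$ also gives $\big||u(\zeta)|-1\big|\le\eta$. It follows that
$$|a(\zeta)-b(\zeta)|\le|1-u(\zeta)|\le2916(2Q+3)\delta^2\le\delta,$$
where the last inequality uses $\delta\le e^{-10000J}$. This contradicts the loudness of $\zeta$.

**Step 3: $\widetilde G$ is small inside the half-plane.**

Let $X/2\le\sigma\le3X/2$ and $|y|\le21X$. By Step 2, the kernel in (1) gives the quiet frequencies a mass of at least
$$\frac X2\cdot\frac{X/2}{\pi\big((3X/2)^2+(23X)^2\big)}>\frac1{7000}.$$
Since $\log|\widetilde G(i\xi)|\le0$ for all real $\xi$, we obtain
$$|\widetilde G(\sigma+iy)|\le\delta^{1/7000}=e^{-10K/7}. \tag{4}$$

**Step 4: removing the window.**

Let $\operatorname{Re}s=X$ and $|\operatorname{Im}s|\le21X$. Completing the square in the Gaussian integral gives
$$\mathbb E\big[\widetilde G(s-hZ)\,\mathbf 1_{|hZ|\le X/2}\big]
=\sum_{n\ge0}\gamma(n)e^{-sn}\Pr\big[|hZ+h^2n|\le X/2\big].$$
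By (4), the left side has modulus at most $e^{-10K/7}$. The right side differs from $G(s)$ by at most
$$\sup_{n\ge0}\ e^{-Xn}\Pr\big[|hZ+h^2n|>X/2\big].$$
If $h^2n\le X/4$, the probability is at most $2e^{-Q^2\kappa/32}$. Otherwise $e^{-Xn}\le e^{-Q^2\kappa/4}$. Since $Q\ge2$ and $K\ge1$,
$$|G(s)|\le e^{-10K/7}+2e^{-2500K}\le e^{-K}.\qquad\blacksquare$$

*Proof of Proposition 4.* Choose a letter that exactly one of $U,V$ carries at position $p$. Let $\tau$ be the test of order one for that letter. Then
$$|G_\tau(1)|\ge\frac1{2L}\Big(1-\sum_{n\ge1}e^{-n}\Big)>\frac1{5L}>e^{-3J^2}.$$
So $H(1,1,3J^2)$ fails. By $J$ applications of Lemma 5, $H(1/L,\,4^J,\,3J^2\,10^{6J})$ fails too.

Since $3J^2\le10^J$, there are a test $\tau'$ of order $t\le4^J$ and a number $s$ with
$$\operatorname{Re}s=1/L,\qquad |\operatorname{Im}s|\le21/L,\qquad |G_{\tau'}(s)|>\exp(-10^{7J}).$$
As $B\ge22$, we have $s\in\mathcal C_B$. The statistic $\Phi$ defined by $\tau'$ and $s$ satisfies
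$$\Phi(U)-\Phi(V)=(2L)^te^{-sp}\,G_{\tau'}(s).$$
Finally, $|(2L)^te^{-sp}|\ge4/e>1$. $\blacksquare$

## 4. A signed average on the cube

For a finite set $I$, a number $\rho>0$ and a function $F:2^I\to\mathbb C$, define
$$\mathbb A F=\sum_{D\subseteq I}(-\rho)^{|D|}(1+\rho)^{|I|-|D|}F(D).$$
Formally, this is the expectation when each coordinate belongs to $D$ with probability $-\rho$. If $F$ is supported on $D=\emptyset$, then $\mathbb A$ amplifies its value by $(1+\rho)^{|I|}$. The next lemma shows that a large class of functions is not amplified at all.

**Lemma 6.** *Let $P=\sum_y\lambda_y\chi_y$ be a finite sum, where $\lambda_y\in\mathcal C_B$ and each $\chi_y:2^I\to[1,M]$ depends on at most $k$ coordinates. If $\rho=1/(4kBM)$, then $|\mathbb Ae^{-P}|\le1$.*

*Proof.* We use induction on $|I|$. If $I=\emptyset$, the claim holds because $\operatorname{Re}P\ge0$. Note that the hypotheses are preserved by fixing coordinates and by multiplying $P$ by a real number $u\ge0$.

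Put $z(u)=\mathbb Ae^{-uP}$ and $\Lambda=P(\emptyset)$. Then $z(0)=1$ and
$$z'(u)+\Lambda z(u)=-\sum_y\lambda_y\,\mathbb A\big[(\chi_y-\chi_y(\emptyset))e^{-uP}\big].$$

Let $E_y$ be a set of at most $k$ coordinates that determines $\chi_y$. Split the $y$-th signed average according to $T=D\cap E_y$. The term $T=\emptyset$ vanishes. For $T\neq\emptyset$, the induction hypothesis applies to the remaining average over $I\setminus E_y$. So the $y$-th signed average has modulus at most
$$M\sum_{\emptyset\ne T\subseteq E_y}\rho^{|T|}(1+\rho)^{|E_y|-|T|}
\le M\big((1+2\rho)^k-1\big)\le M\big(e^{1/(2BM)}-1\big)\le\frac1B.$$

Using $\chi_y(\emptyset)\ge1$, we get
$$|z'(u)+\Lambda z(u)|\le\sum_y\frac{|\lambda_y|}{B}\le\sum_y\operatorname{Re}\lambda_y\le\operatorname{Re}\Lambda.$$
Thus the derivative of $e^{u\Lambda}z(u)$ has modulus at most $e^{u\operatorname{Re}\Lambda}\operatorname{Re}\Lambda$. Integrating over $[0,1]$ gives $|e^\Lambda z(1)|\le e^{\operatorname{Re}\Lambda}$, so $|z(1)|\le1$. $\blacksquare$

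## 5. Small witnesses and decidability

### Proof of Theorem 2

Let $w$ be a smallest input with $f_j(w)\ne g_j(w)$ for all $j$, and let $N$ be its size. We may assume $N\ge2$.

**Cutting the input.** The input contains $m\ge N/(4C)-1$ disjoint pieces, each of size in $[C,2C)$. For words, take consecutive factors of length $C$.

For trees, repeatedly cut off a subtree of the remaining tree that is minimal among those with at least $C$ nodes. Stop when fewer than $C$ nodes remain. Each part has fewer than $2C$ nodes, so there are at least $(N-C)/(2C)$ parts. An edge from a part to a child outside it leads to the root of another part. Hence at most half the parts have two or more such edges. The other parts are the required pieces.

For each of the $m$ pieces, choose an $\equiv_{r+k}$-equivalent piece of size less than $C$. For $D\subseteq\{1,\dots,m\}$, let $w_D$ be obtained by replacing the pieces indexed by $D$. If $D\ne\emptyset$, then $w_D$ is smaller than $w$.

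Call the locations of the $m$ pieces *slots*. A *cell* is a slot or a single element outside the slots. The cells partition each $w_D$ into sets of size at most $2C$.

**Lemma 7.** *Let $\bar a$ be a tuple of elements of $w_D$ that avoids the slots in the symmetric difference $D\triangle D'$. Let $\bar b$ be a tuple of at most $k$ elements of $w_D$. Then there is a tuple $\bar b'$ in $w_{D'}$ such that*
$$(w_D,\bar a,\bar b)\equiv_r(w_{D'},\bar a,\bar b').$$
*Each entry of $\bar b'$ lies in the same cell as the corresponding entry of $\bar b$, and equals it unless that cell is a slot in $D\triangle D'$.*

*Proof.* In each changed slot, Duplicator wins the $(r+k)$-round MSO game between the two pieces. She uses at most $k$ rounds to answer the entries of $\bar b$ in that slot, which defines $\bar b'$. She then plays $r$ further rounds cell by cell, copying the moves in unchanged cells. Atomic relations between different cells are determined by the cells and by the root and hole markers, so this strategy wins. $\blacksquare$

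**A function supported on one corner.** Let $J=\lceil\sqrt{k\log_2N}\,\rceil$. All outputs on $w$ have length at most $N^k\le2^{J^2}$. For each $j$, let $\Phi_j$ be the statistic that Proposition 4 gives for $f_j(w)$ and $g_j(w)$. Define
$$F(D)=\prod_{j=1}^\ell\big(\Phi_j(f_j(w_D))-\Phi_j(g_j(w_D))\big).$$
Put $B=11\cdot2^J$, $M=(2C)^k$ and $\rho=1/(4kBM)$. By minimality of $w$, we have $F(D)=0$ for all $D\ne\emptyset$. Therefore
$$|\mathbb AF|\ge(1+\rho)^m\exp(-\ell\,10^{7J}). \tag{5}$$

**The upper bound.** Expand $F$ into $2^\ell$ signed products $\prod_j\Phi_j(h_j(w_D))$, where $h_j\in\{f_j,g_j\}$, and fix one of them.

Every output position is a $k$-tuple of input elements. So the product is a sum over tuples $\bar a$ of $n$ elements of $w_D$, for a fixed $n\le k\ell4^J$. All these elements come from $w$ or from the replacement pieces. Hence at most $(2N)^n$ tuples $\bar a$ occur as $D$ varies.

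Fix such an $\bar a$. The sets $D$ for which $\bar a$ lies in $w_D$ form a subcube, obtained by fixing the status of the at most $n$ slots that meet $\bar a$. Outside this subcube, $\bar a$ contributes nothing.

Consider the condition that $\bar a$ lists output positions satisfying the conditions $\pi$ of the tests. It is expressed by a formula of rank at most $r$. By Lemma 7, its truth value is constant on the subcube. If it is false, $\bar a$ contributes nothing.

If it is true, $\bar a$ contributes $e^{-P(D)}$. Here $P(D)$ is a linear combination, with coefficients in $\mathcal C_B$, of anchor positions $q_1$ and distances $|q_\mu-q_\nu|$ in the outputs. Each of these numbers counts the output positions in an interval specified by $\bar a$. It therefore has the form
$$\#\{\bar b\in(w_D)^k : w_D\models\psi(\bar a,\bar b)\},$$
where $\psi$ is a Boolean combination of the formulas of the interpretation. In particular, $\psi$ has rank at most $r$.

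Split this count as $\sum_{\bar c}\chi_{\bar c}(D)$, according to the $k$-tuple $\bar c$ of cells containing the entries of $\bar b$. On the subcube, Lemma 7 shows that:

- $\chi_{\bar c}$ depends only on the status of the at most $k$ slots in $\bar c$;
- if $\chi_{\bar c}$ is nonzero at one point, it is nonzero at every point.

Discard the functions that are identically zero. The others take values in $[1,M]$. Thus Lemma 6 applies to $P$ on the free coordinates of the subcube.

The fixed coordinates contribute a weight of modulus at most $(1+\rho)^n\le2^n$. Summing over the tuples $\bar a$ and the $2^\ell$ products gives
$$|\mathbb AF|\le2^\ell(4N)^{k\ell4^J}. \tag{6}$$

**Comparing the bounds.** We have $\ln(1+\rho)\ge\rho/2$ and $k\ln(4N)\le3J^2$. So (5) and (6) give
$$m\rho/2\le\ell\,(10^{7J}+1+3J^24^J)\le2\ell\,10^{7J}.$$
Thus $m\le176\,k\ell(2C)^k(2\cdot10^7)^J$, and
$$N\le4C(m+1)\le k\ell(2C)^{k+1}2^{34J}.$$
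By the inequality of arithmetic and geometric means,
$$34J\le34+34\sqrt{k\log_2N}\le612k+\tfrac12\log_2N.$$
Hence $\sqrt N\le k\ell(2C)^{k+1}2^{612k}\le\ell(2C)^{615k}$. This proves Theorem 2. $\blacksquare$

### Proof of Theorem 1

Given two interpretations, pad them to a common dimension by repeating a coordinate. Compute $C$, and compare their outputs on all inputs of size at most $(2C)^{1300k}$. By Theorem 2, this decides equivalence.

For polyregular functions, first check the words of length at most one. Then translate both functions into interpretations that output the empty word on those inputs.

For a context-free language, again check words of length at most one separately, and take a grammar in Chomsky normal form for the rest. Its derivation trees form an MSO-definable set, and the left-to-right order on leaves is MSO-definable. Relativise both interpretations to the leaves, and let them output the empty word on trees that are not derivation trees. This reduces the problem to equivalence of tree-to-word interpretations. $\blacksquare$

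**Complexity.** For words, one may take $C$ to be one more than the number of $\equiv_{r+k}$-classes. The running time is then bounded by a tower of exponentials whose height is linear in the size of the interpretations. No elementary bound is possible for this input format: satisfiability of first-order logic on words, which is non-elementary [23], reduces to inequivalence.

## 6. Finite-valued relations

Theorem 2 gives an algorithm for the following problem.

> $(\dagger)$ Given a regular language $\mathcal K$ and polyregular functions $f_1,g_1,\dots,f_\ell,g_\ell$, is there a word $w\in\mathcal K$ with $f_j(w)\ne g_j(w)$ for all $j$?

Indeed, make all outputs empty outside $\mathcal K$ and proceed as above.

To prove Theorem 3 we need one further ingredient, a cover by irreducible languages. Irreducible components are used in a related way for weighted automata by Bell and Smertnig [1].

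### 6.1 Irreducible languages

Fix a finite family $\mathcal F$ of polyregular functions on $A^*$. Call a language *open* if it is a finite intersection of sets
$$\{w: f(uwv)\ne g(uwv)\},\qquad f,g\in\mathcal F,\quad u,v\in A^*.$$
Call a language *irreducible* if, whenever it meets two open sets, it meets their intersection.

**Proposition 8.** *$A^*$ is a finite union of irreducible regular languages.*

A *loop program* is built by sequential composition, and by loops over all input positions in increasing or decreasing order, from instructions "if $\psi(\bar x)$ then output $a$". Here $\psi$ is an MSO formula.

Every polyregular function is computed by a loop program. To see this, start from a for-program [2, 5]. Whether a given output instruction is executed for given values of its enclosing loop variables can be decided by a for-program reading the input with those values marked. This property is therefore regular, and hence MSO-definable. Use it as the guard of the instruction, and remove all other conditionals and all Boolean variables.

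Choose loop programs for $\mathcal F$, with loop depth at most $k$ and guards of rank at most $r$. Let $E$ be an $\equiv_r$-class of nonempty words that is *idempotent*, meaning $EE\subseteq E$.

A *$j$-site* is an expression $z(yz)^n$, where $y\in E$, $z\in E^{2^j}$, and $n$ is a variable ranging over $\mathbb N=\{0,1,\dots\}$. For $j\ge1$, a $j$-site is also a $(j-1)$-site. A *$j$-family* $w(\bar n)$ is a concatenation of fixed words and $j$-sites with distinct variables.

Write $\binom Wv$ for the number of occurrences of $v$ as a subsequence of $W$.

**Lemma 9.** *Run a loop program of depth at most $j$ on a $j$-family, placing any free position variables at fixed positions of the fixed words. Let $W(\bar n)$ be the output. For every word $v$, the function $\binom{W(\bar n)}v$ is a polynomial in $\bar n$.*

*Proof.* We use induction on the program. Every value of a site lies in $E$, so a guard has a constant truth value. Sequential composition is handled by
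$$\binom{WW'}v=\sum_{v=v'v''}\binom W{v'}\binom{W'}{v''}.$$

Consider an increasing loop; the decreasing case is symmetric. For each site, write $z=z'z''$ with $z',z''\in E^{2^{j-1}}$, and put $c=z''yz'$. The site equals $z'c^nz''$. Both $z'c^n$ and $c^nz''$ are $(j-1)$-sites.

If the loop variable is at one of the finitely many positions in the fixed words or in these outer factors $z',z''$, the induction hypothesis applies to the loop body.

If the loop variable is in copy $i+1$ of $c$, write the site as
$$(z'c^i)\;c\;(c^{n-1-i}z'').$$
This consists of two $(j-1)$-sites around a fixed word. Let $W_i$ be the output produced while the loop variable traverses that copy. By induction, its subsequence counts are polynomials in $i$ and $\bar n$, for $0\le i<n$.

For nonempty $v$,
$$\binom{W_0\cdots W_{n-1}}v=\sum_{\substack{v=v_1\cdots v_d\\ v_e\text{ nonempty}}}\ \sum_{0\le i_1<\dots<i_d<n}\ \prod_{e=1}^d\binom{W_{i_e}}{v_e}.$$
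These iterated sums of polynomials are polynomials, for all $n\ge0$. The output of the whole loop is a concatenation of a fixed number of the words just considered. $\blacksquare$

Distinct words differ in some subsequence count. So Lemma 9 has the following consequence.

> $(*)$ If an open set meets a $k$-family $w(\bar n)$, it contains $w(\bar n)$ for all $\bar n$ outside the zero set of some nonzero polynomial. In particular, every $k$-family is irreducible.

*Proof of Proposition 8.* Singletons are irreducible. We establish three further facts.

*(i) If $X$ and $Y$ are irreducible, so is $XY$.*

Suppose that $x_1y_1\in O_1$ and $x_2y_2\in O_2$, where $O_1,O_2$ are open, $x_i\in X$ and $y_i\in Y$. The two open sets $\{x:xy_i\in O_i\}$ meet $X$, so they share some $x\in X$. The two open sets $\{y:xy\in O_i\}$ meet $Y$, so they share some $y\in Y$. Then $xy\in O_1\cap O_2$.

*(ii) If $E$ is idempotent and $z,z'\in E^{2^k}$, then $zEz'$ is irreducible.*

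Suppose that $a=zy_1z'\in O_1$ and $b=zy_2z'\in O_2$, with $y_1,y_2\in E$. The following are $k$-families contained in $zEz'$:
$$ab^n=zy_1\cdot z'(zy_2z')^n,\qquad a^nb=z(y_1z'z)^n\cdot y_2z',$$
$$a^{n+1}b^{n'+1}=z(y_1z'z)^n\cdot y_1z'\cdot z(y_2z'z)^{n'}\cdot y_2z'.$$
By $(*)$, for all sufficiently large $n$ we have $ab^n\in O_1$ and $a^nb\in O_2$. So both open sets meet the third family. That family is irreducible, so it meets $O_1\cap O_2$.

*(iii) If $E$ is idempotent and $X,Y\subseteq E^{2^k}$ are irreducible, so is $XEY$.*

Take a word of $XEY$ in each of two open sets. As in (i), we can make their $X$-factors equal and then make their $Y$-factors equal, keeping each word in its open set. Now apply (ii).

To finish, define
$$F_0=A,\qquad F_{i+1}=F_i\cup F_iF_i\cup\bigcup_{E\text{ idempotent}}(F_i\cap E)^+.$$
Simon's factorisation forest theorem [22] says that $F_i=A^+$ for some $i$. We show by induction that each $F_i$ is covered by finitely many irreducible regular languages, each contained in one $\equiv_r$-class.

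For $F_0$, use singletons. Given a cover of $F_i$, fact (i) handles $F_iF_i$ and the words of $(F_i\cap E)^+$ with at most $2^{k+1}$ factors. A word with more factors lies in some $XEY$, where $X$ and $Y$ are each a product of $2^k$ members of the cover contained in $E$. There are finitely many such languages. They are regular and contained in $E$, and they are irreducible by (i) and (iii).

Finally, add the singleton containing the empty word. $\blacksquare$

### 6.2 Proof of Theorem 3

Let $R=\{(\mathrm{in}(v),f(v)):v\in S\}$. Encode tuples of words of equal length as words over a product alphabet. Let $\mathcal K$ be the regular language of tuples $(v_0,\dots,v_\ell)$ of runs in $S$ with the same input.

**Valuedness.** The relation $R$ fails to be $\ell$-valued exactly when some tuple in $\mathcal K$ satisfies $f(v_i)\ne f(v_j)$ for all $i<j$. This is an instance of $(\dagger)$, which proves part 1.

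**Inclusion in a union of functions.** Let $g_1,\dots,g_\ell$ be polyregular functions restricted to regular domains. Extend each by outputting a fresh letter outside its domain. Then $R\not\subseteq\bigcup_jg_j$ exactly when some $v\in S$ satisfies $f(v)\ne g_j(\mathrm{in}(v))$ for all $j$. This is again an instance of $(\dagger)$. So part 3 follows from parts 1 and 2.

**Existence of a decomposition.** Suppose that $R$ is $\ell$-valued. Apply Proposition 8 to the family consisting of the functions $(v_0,\dots,v_\ell)\mapsto f(v_i)$, the characteristic function of $\mathcal K$, and the constants $0$ and $1$.

Both $\mathcal K$ and its complement are open. So each irreducible language is contained in $\mathcal K$ or disjoint from it. Hence $\mathcal K$ is a finite union of irreducible regular languages.

None of these languages meets all the open sets $\{f(v_i)\ne f(v_j)\}$ with $i<j$. Otherwise it would meet their intersection, contradicting $\ell$-valuedness. So on each of them, one fixed equality $f(v_i)=f(v_j)$ holds throughout.

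Project each language onto its two coordinates $i,j$, take the union, and close it under symmetry. This gives a letter-to-letter regular relation $\sim$ on $S$ with two properties:

- related runs have the same input and the same output;
- among any $\ell+1$ distinct runs with the same input, two are related.

We now select runs lexicographically, as in [13]. Let $S'$ consist of the runs that are not related to a lexicographically smaller run. The language $S'$ is regular and contains at most $\ell$ runs per input. It also contains the least run producing each pair in $R$.

For $1\le j\le\ell$, the partial function that maps an input to its $j$-th run in $S'$ has a letter-to-letter regular graph, so it is rational. Compose it with $f$ to obtain $g_j$. Then $R=\bigcup_jg_j$.

**Effectiveness.** Enumerate the regular languages $S'\subseteq S$ that contain at most $\ell$ runs per input; these conditions are decidable. For each one, construct $g_1,\dots,g_\ell$ as above and test whether $R\subseteq\bigcup_jg_j$. The reverse inclusion always holds. By the existence proof, the procedure terminates. $\blacksquare$
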